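\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LO}{\mathrm{LO}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title[Embedding theorems for isolated left orderings]{Universality of isolated left orderings and a theorem of Boone--Higman type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every countable left-ordered group embeds, preserving the ordering, into a group whose positive cone is a finitely generated semigroup. We also prove that a left ordering of a finitely generated group is decidable if and only if it extends to an isolated left ordering of a finitely presented group. In particular, uncountably many groups have finitely generated positive cones, and the word problems of the finitely presented ones obey no common recursive time bound.
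\end{abstract}

\maketitle

\section{Introduction}

A {\em left ordering} $<_G$ of a group $G$ is a total ordering invariant under left multiplication. It is determined by its {\em positive cone}, the semigroup of elements greater than $1$. The left orderings of $G$ form a compact, totally disconnected space $\LO(G)$ \cite{si}. An ordering is {\em isolated} in this space when it is the only left ordering for which a certain finite set of elements is positive. This happens, in particular, if its positive cone is a finitely generated semigroup. As in \cite{i2}, the {\em rank} $r(<_G)$ is the least number of generators of the positive cone.

Many familiar groups have no isolated ordering: free products \cite{ri}, closed hyperbolic surface groups \cite{abr}, and countable virtually solvable groups with infinitely many orderings \cite{rt}. Apart from the groups with finitely many orderings, the main known sources of isolated orderings are the following.

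\begin{enumerate}
\item {\em Braid groups.} Dubrovina and Dubrovin found a finitely generated positive cone in each braid group \cite{dd}.
\item {\em Amalgamated free products.} Navas \cite{na} and Ito \cite{i1} treated the groups $\gen{x,y\mid x^m=y^n}$. Ito then showed how to amalgamate two groups with isolated orderings, under cofinality and invariance assumptions \cite{i2}, and extended the method in \cite{i3}. Dehornoy obtained related families from triangular presentations \cite{de}.
\item {\em Products $\FF_m\times\Z$}, where $\FF_m$ is free of even rank $m$. These have isolated orderings \cite{mr,mmrt}, and even finitely generated positive cones \cite{su}.
\end{enumerate}

These constructions start from a special presentation, or from orderings which are already isolated. They leave open how much an isolated ordering restricts a group. Our first theorem says that it puts no restriction on the ordered subgroups, nor on the retracts.

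\begin{theorem}[Universality]\label{thm:univ}
Let $<_H$ be a left ordering of a countable group $H$. There are a group $X$ containing $H$ and a left ordering $<_X$ of $X$ with the following properties.
\begin{enumerate}
\item[(i)] The positive cone of $<_X$ is finitely generated. In particular, $<_X$ is isolated.
\item[(ii)] The restriction of $<_X$ to $H$ is $<_H$.
\item[(iii)] $r(<_X)$ is bounded by an absolute constant.
\end{enumerate}
If $H$ is finitely generated, then $H$ is a retract of a group $X$ satisfying {\rm (i)} and {\rm (ii)}.
\end{theorem}

For finitely presented groups there is exactly one restriction. The {\em order-decision problem} \cite{i2} asks whether a given word in the generators represents a positive element. A solution of it also solves the word problem.

\begin{theorem}[Boone--Higman theorem for isolated orderings]\label{thm:bh}
Let $<_H$ be a left ordering of a finitely generated group $H$. The following are equivalent.
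\begin{enumerate}
\item[(i)] The order-decision problem for $<_H$ is solvable.
\item[(ii)] $<_H$ extends to an isolated left ordering of a finitely presented group containing $H$.
\item[(iii)] $<_H$ extends to a left ordering with finitely generated positive cone of a finitely presented group $X$ containing $H$.
\end{enumerate}
If these hold and $H$ is finitely presented, then $X$ can be chosen to retract onto $H$.
\end{theorem}

Boone and Higman characterized solvability of the word problem by embeddings into simple subgroups of finitely presented groups \cite{bh}. A proof of their conjecture that the simple group can itself be finitely presented has recently been announced \cite{oa}; we do not use it. In Theorem \ref{thm:bh} isolation plays the role of simplicity, and, as in the conjecture, it is required of the finitely presented group itself.

The closest earlier embedding theorems are those of Bludov and Glass \cite{bg}, who proved left-orderable versions of the Higman and Boone--Higman theorems, and of Darbinyan and Steenbock \cite{ds}, who embedded every countable left-ordered group into a finitely generated simple left-ordered group, preserving computability. These results do not provide isolated orderings.

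The proofs have three ingredients. First, we introduce {\em flags}, a flexible substitute for finitely generated positive cones, and show that a flag becomes a finitely generated cone after taking a direct product with a suitable finitely presented group. That a direct factor can simplify positive cones was seen in \cite{mr,ars,su}. Second, we let $H$ act affinely on an ordered module, and choose the base point so that its stabilizer does not involve $H$. This stabilizer can then be replaced by any group mapping onto it, in particular by one with a flag. Third, we make the affine group finitely presented by encoding an algorithm in unitriangular matrices, which preserve a lexicographic ordering whatever their entries are.

Section \ref{sec:const} contains the proofs of both theorems. Section \ref{sec:exam} gives examples.

\section{Construction of isolated left orderings}\label{sec:const}

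We write $[a,b]=aba^{-1}b^{-1}$ and $\N=\{0,1,\ldots\}$. Maps are composed from right to left. Let $D$ be the set of dyadic rationals in $(0,1)$ and let $F$ be Thompson's group, acting on $D$. We use the following standard facts \cite{cfp}. The group $F$ is finitely presented and is transitive on increasing $r$-tuples of $D$, with stabilizers isomorphic to $F^{r+1}$. Near $0$, each element of $F$ is multiplication by a power of $2$.

\subsection{Chains and flags}

\begin{definition}
A {\em $G$-chain} is a totally ordered set with an order-preserving action of $G$. It is {\em finitely generated} if it has finitely many orbits, and there are finitely many orbits of pairs $(p,p')$ with $p<p'$, called {\em edges}, such that a directed path of edges leads from each point to each larger point.

A {\em flag} of length $n$ in $G$ is a sequence of subgroups $1=G_0\subsetneq G_1\subsetneq\cdots\subsetneq G_n=G$, together with orderings making each $G_i/G_{i-1}$ a finitely generated $G_i$-chain.
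\end{definition}

Given a flag, put $P_i=\{g\in G_i\mid gG_{i-1}>G_{i-1}\}$. The union of the $P_i$ is the positive cone of a left ordering of $G$, the {\em flag ordering}. Represent the orbits of edges of $G_i/G_{i-1}$ by pairs $(G_{i-1},tG_{i-1})$, with $t$ in a finite set $T_i$. Then $P_i$ is the semigroup generated by $G_{i-1}T_iG_{i-1}$, and $T_1\cup\dots\cup T_i$ generates the group $G_i$. If a normal subgroup $N$ and the quotient $G/N$ have flags, then concatenating them gives a flag of $G$.

We use the following theorem of Navas \cite{na} (see also \cite{i1,i2}): for $m\geq2$, the elements $b=xy^{-m}$ and $y$ generate a positive cone of $\gen{x,y\mid x^2=y^{m+1}}$. Since $y=by^mb$, the element $b$ is the least positive element, so $\gen b$ is convex. The next lemma is a weak form of the result of \cite{su}, with the convex subgroup recorded.

\begin{lemma}\label{lem:free}
For even $m\geq 2$, the group $\FF_m\times\Z$ has a flag of length two.
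\end{lemma}
\begin{proof}
Let $G=\gen{x,y\mid x^2=y^{m+1}}$. The $G$-chain $G/\gen b$ is generated by the orbit of the edge $(\gen b,y\gen b)$. Let $G'$ be the kernel of the natural map $G\to\Z/2\times\Z/(m+1)$. Modulo the central subgroup $\gen{x^2}$, it is the kernel of $\Z/2*\Z/(m+1)\to\Z/2\times\Z/(m+1)$, which is free of rank $m$. Hence $G'\cong\FF_m\times\Z$.

The image $(1,1)$ of $b$ generates $G/G'$, because $m+1$ is odd. So $G'$ is transitive on $G/\gen b$, with infinite cyclic stabilizer. It has finitely many orbits of edges because it has finite index. Finally, $\Z$ has a flag of length one.
\end{proof}

We also need a version of the Rips construction \cite{rips}.

\begin{lemma}\label{lem:rips}
For every finitely presented group $Q$ there is a surjection $J\to Q$ with finitely generated kernel, where $J$ is finitely presented and has a flag.
\end{lemma}
\begin{proof}
Present $Q$ as the quotient of a free group $E$ of odd rank by relators $r_1,\dots,r_n$. Put $E_1=E*\gen c$. Consider the automorphisms of $E_1$ which fix $E$ and send $c$ to $ece^{-1}$, for $e$ in a basis of $E$, or to $r_jc$. Let a free group $E_2$ of even rank act on $E_1$ through a surjection onto the group they generate. The finitely presented group $J=(E_1\rtimes E_2)\times\Z^2$ has the normal subgroup $E_1\times\Z$ with quotient $E_2\times\Z$, so it has a flag.

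Killing $c$, $E_2$ and $\Z^2$ defines a surjection $J\to Q$. Its kernel is generated by $E_2$, $\Z^2$, and the elements $wcw^{-1}$ and $wr_jw^{-1}$ with $w\in E$. The $E_2$-orbit of $c$ contains all $wcw^{-1}$ and $wr_jcw^{-1}$. Hence the kernel is generated by $c$, $E_2$ and $\Z^2$.
\end{proof}

\subsection{A criterion for finite generation}

Let $B=\gen{x,y\mid x^2=y^3}$ be the $3$-strand braid group, with the positive cone generated by $b=xy^{-2}$ and $y$. Define $\chi\colon B\to\Z$ by $\chi(x)=3$ and $\chi(y)=2$, so that $\chi(b)=-1$. Put
\[ L_n=\Z[1/2]^n\rtimes B, \]
where $g\in B$ acts as multiplication by $2^{\chi(g)}$. The kernel of $\chi$ is free of rank two, and $L_n$ is an ascending HNN extension of $\Z^n\times\ker\chi$. So $L_n$ is finitely presented.

\begin{proposition}\label{prop:flag}
If $G$ has a flag of length $n$, then the flag ordering extends to a left ordering of $G\times L_n$ with finitely generated positive cone. Its rank is bounded in terms of $|T_1|+\dots+|T_n|$.
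\end{proposition}
\begin{proof}
Extend $\chi$ to $G_i\times L_i$ through the projection to $B$. We construct by induction an ordering of $G_i\times L_i$ with finitely generated cone, which extends the orderings of $G_i$ and $B$ and satisfies:
\begin{enumerate}
\item[$(\dagger)$] some finite set $C\subset\chi^{-1}(-1)$ generates a semigroup which is unbounded below.
\end{enumerate}
For $i=0$ the group is $B$. The element $z=y^3$ is central and larger than $b$ and $y$, so its powers are unbounded in both directions. We take $C=\{z^{-1}b^{-5}\}$.

Suppose that $N=G_{i-1}\times L_{i-1}$ has been ordered, with cone $P$. We extend the ordering in two steps.

{\em Step 1.} Write $N'=G_{i-1}\times L_i=\Z[1/2]\rtimes N$, with product
\[ (r,g)(r',g')=(r+2^{\chi(g)}r',gg'). \]
The set $P'=P\cup\{(r,g)\mid r>0\}$ is a positive cone. Let $\Pi\subset P'$ be the semigroup generated by $P$, $(1,1)$, and the elements $(1,b^{-1}c)$ for $c\in C$. Put $U=\{g\in N\mid(1,g)\in\Pi\}$. Then $1\in U$, and $U$ is closed upwards since $UP\subset U$. Moreover $CU\subset U$, because
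\[ (0,b)(1,b^{-1}c)(1,g)=(\tfrac12,c)(1,g)=(1,cg). \]
By $(\dagger)$, $U=N$. As $b,y\in P$, we have $\chi(P)=\Z$. Multiplying on the left by $P$, we find that $\Pi$ contains $(2^e,g)$ for all $e\in\Z$ and $g\in N$. Every positive dyadic rational is a sum of powers of $2$, so $\Pi=P'$. Thus $P'$ is finitely generated.

{\em Step 2.} The set $P''=P'\cup(P_i\times L_i)$ is a positive cone of $G_i\times L_i$, and it is generated by $P'$ and $N'T_iN'$. Put $\nu=(-1,1)\in L_i$, in the notation of Step 1. Given $g,g'\in N'$, choose $\ell=(r,y^e)\in L_i$ with $r$ so large that $\ell>g^{-1}$, and then $e$ so large that $\ell\nu=(r-4^e,y^e)<g'$. Each $t\in T_i$ commutes with $L_i$, so
\[ gtg'=(g\ell)\,(t\nu)\,\bigl((\ell\nu)^{-1}g'\bigr)\in P'(t\nu)P'. \]
Hence $P''$ is generated by $P'$ and the finite set $T_i\nu$.

For $(\dagger)$, take the elements $bt^{\pm1}$ with $t\in T_1\cup\dots\cup T_i$. The semigroup they generate projects onto $G_i$, and $G_i/G_{i-1}$ has no least element. This completes the induction. Counting the generators gives the last assertion.
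\end{proof}

\subsection{An ordered module}

From now on $H$ is a non-trivial, finitely generated, left-ordered group. Put
\[ K=H*\gen q*\gen s,\qquad \Omega=\Q\setminus\Z[1/2], \]
where $q$ and $s$ have infinite order.

\begin{lemma}\label{lem:action}
There is an order-preserving action of $K$ on $\Q$ with the following properties.
\begin{enumerate}
\item[(i)] $q(x)=x/2$, and the stabilizer of $0$ is $\gen q$.
\item[(ii)] For $h\in H$, $h(0)>0$ if and only if $h>_H1$.
\item[(iii)] $\Omega$ is invariant, and $K$ is transitive on its increasing pairs.
\item[(iv)] If the order-decision problem for $<_H$ is solvable, then the action is computable.
\end{enumerate}
\end{lemma}
\begin{proof}
Order $Z=H\times\Q$ lexicographically, with the first factor leading. The group $H$ acts freely on $Z$. Call $x\in\Q$ and $(h,x)\in Z$ {\em dyadic} if $x\in\Z[1/2]$. A {\em block} is the $H$-orbit of a dyadic point of $Z$, or the $\gen q$-orbit of a dyadic point of $\Q$. Every non-empty open interval of $Z$ or $\Q$ meets infinitely many blocks and contains non-dyadic points.

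We construct two order isomorphisms $\alpha,\beta\colon Z\to\Q$, matching dyadic points with dyadic points, as increasing unions of finite partial maps. Start with $\alpha(1,0)=0$, and perform all tasks of the following two kinds in turn.

(a) Add a given point to the domain or to the range of $\alpha$ or $\beta$, if it is not already there. If the point is dyadic, choose its partner in a block which has not been used before.

(b) Let $z_1<z_2$ and $z_1'<z_2'$ be given non-dyadic points of $Z$. Choose $h,h'\in H$ such that $hz_1$ and $h'z_1'$ lie above both current domains. Choose $x_1<x_2$ in $\Omega$ above both current ranges, and set $\alpha(hz_j)=\beta(h'z_j')=x_j$.

Let $h\in H$ act on $\Q$ as $\alpha h\alpha^{-1}$, and let $s$ act as $\beta\alpha^{-1}$. Then (ii) holds. In (b), the element $h'^{-1}s^{-1}h$ sends $\alpha(z_j)$ to $\alpha(z_j')$, which gives (iii). All choices are effective when $<_H$ is decidable, which gives (iv).

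For (i), form a graph whose vertices are the blocks. For each dyadic $z\in Z$ and each $\varphi\in\{\alpha,\beta\}$, it has an edge joining the blocks of $z$ and $\varphi(z)$. By rule (a), this graph is a forest. An element $g\in K\setminus\gen q$ acts as
\[ q^{n_0}(\varphi_1h_1\psi_1^{-1})q^{n_1}\cdots(\varphi_rh_r\psi_r^{-1})q^{n_r},\qquad r\geq1,\quad\varphi_j,\psi_j\in\{\alpha,\beta\}, \]
where $h_j\ne1$ if $\varphi_j=\psi_j$, and $n_j\ne0$ if $\psi_j=\varphi_{j+1}$. Applying the factors successively to $0$ traces a path in the forest. Since $H$ acts freely on $Z$ and $\gen q$ acts freely on $\Q\setminus\{0\}$, this path does not backtrack before its first return to $0$. Therefore it never returns, and $g(0)\ne0$.
\end{proof}

Let $Y_0$ be the disjoint union $K\sqcup\Omega$. Give $k\in K$ the {\em position} $k(0)$, and give $\omega\in\Omega$ the position $\omega$. Order $Y_0$ by position, breaking ties by $kq^m<kq^n$ for $m<n$. Order
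\[ Y=Y_0\times D \]
lexicographically, with the first factor leading. This ordering is dense and has no least element. The group $K$ acts on $Y_0$ from the left, and hence on $Y$. The point $u=(1,\frac12)\in K\times D$ has trivial stabilizer, and for $h\in H$ we have $hu>u$ if and only if $h>_H1$.

For $k\in K$, let $\rho_k$ act on $Y_0$, and hence on $Y$, as right multiplication by $k$ on $K$ and as the identity on $\Omega$. Put $\Sigma=\gen{\rho_q}\times F$, where $F$ acts on the second factor of $Y$. Then $Y$ is a $(K\times\Sigma)$-chain.

Let $A=\Z[Y]$ be the free abelian group on $Y$. Call an element positive if the largest point of its support has positive coefficient. This ordering is invariant under $K\times\Sigma$.

\begin{lemma}\label{lem:module}
There is a set $C_A$ of at most $16$ positive elements of $A$ such that every positive element is a sum of elements $k\sigma c$ with $k\in K$, $\sigma\in\Sigma$ and $c\in C_A$.
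\end{lemma}
\begin{proof}
Put $\omega_\pm=\pm\frac13$. The $(K\times\gen{\rho_q})$-chain $Y_0$ is generated by the orbits of the edges
\[ (1,q),\quad(\omega_-,1),\quad(1,\omega_+),\quad(\omega_-,\omega_+), \]
where $1$ is the identity of $K$. Indeed, the first orbit connects points having the same position. The element $q\rho_q^{-1}$ fixes $1$ and halves $\omega_\pm$. So each $k\in K$ has edges from and to points of $\Omega$ arbitrarily close to $k(0)$. Finally, every increasing pair of $\Omega$ is an edge.

It follows that $Y$ is generated by the pairs $((p,x),(p',x'))$ for which either $(p,p')$ is an edge of $Y_0$, or $p=p'$ and $x<x'$. These form at most $4\cdot3+2$ orbits, and there are two orbits of points. Let $C_A$ represent the orbits of the elements $y\in Y$ and of the elements $y-2y'$, where $(y',y)$ is an edge. Let $\Pi$ be the additive semigroup generated by these orbits.

If $y'<y$, then by density there are arbitrarily long directed paths $y'=y_0,\dots,y_r=y$. Since
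\[ y-2^ry'=\sum_{j=1}^r2^{r-j}(y_j-2y_{j-1}) \]
and $y'\in\Pi$, we get $y-my'\in\Pi$ for every $m\in\Z$. Now let $a=ny+\sum n_jz_j$ with $n>0$ and all $z_j<y$. Choose $y'<y$ above all $z_j$, and put $m=\sum|n_j|$. Then
\[ a=(n-1)y+(y-my')+\sum(|n_j|y'+n_jz_j)\in\Pi.\qedhere \]
\end{proof}

\subsection{The affine group}\label{sec:affine}

Fix a finite symmetric generating set $\Sigma_0$ of $\Sigma$, consisting of $\rho_q^{\pm1}$ and elements of $F$. Call a finite set $\mA\supset\Sigma_0$ of $K$-equivariant maps $Y\to Y$ {\em admissible} if every point of $Y$ equals $wu$ for some word $w$ in $\mA$. These maps need not be injective or order-preserving. We extend them linearly to $A$, and write $1$ for the empty word.

For example, define $\pi$ by $\pi(k,x)=(k\omega_+,x)$ on $K\times D$, and as the identity on $\Omega\times D$. Then $\Sigma_0$, $\pi$, and the $\rho_k$ for $k$ in a finite symmetric generating set of $K$ form an admissible set.

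Fix an admissible set $\mA$. Let $\widehat V$ be the group of formal sums $\sum_{i\in D}a_ie_i$, with $a_i\in A$, whose support is finite in $[\varepsilon,1)$ for every $\varepsilon>0$. Let $V$ be the subgroup of finite sums. The {\em degree} of a non-zero sum is the largest $i$ with $a_i\neq0$, and the sum is positive if this $a_i$ is positive. We put $\deg0=0$. The group $K$ acts on all coefficients simultaneously.

Let $Q$ be the group generated by the following automorphisms of $\widehat V$:
\begin{itemize}
\item $f\in F$, which sends $ae_i$ to $ae_{f(i)}$;
\item $d_i(\sigma)$, for $\sigma\in\Sigma_0$, which replaces the single coefficient $a_i$ by $\sigma a_i$;
\item $t_{ij}(w)$, for $i<j$ and a word $w$ in $\mA$, which replaces $a_i$ by $a_i+wa_j$.
\end{itemize}
They preserve $V$ and the ordering, and commute with $K$. The $t_{ij}(w)$ generate a group of McLain type \cite{mc}. Since $[t_{ij}(w),t_{jk}(w')]=t_{ik}(ww')$ and $F$ is transitive on increasing pairs, $Q$ is finitely generated, by a number of elements bounded in terms of $|\mA|$.

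\begin{proposition}\label{prop:affine}
Let $J$ be a group with a flag, acting on $V$ through a surjection $J\to Q$. Then
\[ W=V\rtimes(K\times J) \]
has a flag whose ordering restricts to $<_H$ on $H$.
\end{proposition}
\begin{proof}
The group $W$ acts affinely on $\widehat V$, preserving the ordering. Consider the point
\[ \xi=\sum_{n\geq1}u\,e_{2^{-n}}. \]
Each generator of $Q$ fixes $\xi$ modulo $V$. For $f\in F$, this is because $f$ is multiplication by a power of $2$ near $0$. On the other hand, $k\xi-\xi\notin V$ for $k\in K\setminus\{1\}$. So the orbit $W\xi$ is the disjoint union of the cosets $k\xi+V$, and the stabilizer of $\xi$ is
\[ \{(\xi-j\xi,1,j)\mid j\in J\}\cong J. \]
For $h\in H$ we have $h\xi>\xi$ if and only if $h>_H1$. It remains to show that $W\xi$ is a finitely generated $W$-chain.

As edges we take the translates of the pairs $(\xi,\xi+\delta)$, where $\delta$ is one of the positive elements
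\[ ue_{1/2},\qquad ce_{3/4}-ue_{1/2}\quad(c\in C_A),\qquad ue_{3/4}+g\xi-\xi, \]
and $g$ runs over a finite symmetric generating set of $K$. Thus $(p,p+kj\delta)$ is an edge whenever $p\in k\xi+V$ and $j\in Q$. Call $\eta\in\widehat V$ a {\em $k$-move} if a directed path, possibly empty, leads from $p$ to $p+\eta$ for every $p\in k\xi+V$. The three kinds of edges give three kinds of $k$-moves.
\begin{enumerate}
\item $kue_i+v$, for any $v\in V$ of degree less than $i$. Indeed, $t_{li}(w)^{\pm1}$ adds $\pm(wu)e_l$ to a vector whose $i$-th coefficient is $u$, and the elements $wu$ span $A$.
\item $k\sigma ce_i-kue_l$, for any $l<i$, $\sigma\in\Sigma$ and $c\in C_A$.
\item For any $i\in D$ and $k'\in K$, some move of degree less than $i$ which leads from $k\xi+V$ to $k'\xi+V$. Indeed, an edge of the third kind leads from $k\xi+V$ to $kg\xi+V$, and $F$ makes its degree as small as we like.
\end{enumerate}

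Let $p<p'$ in $W\xi$, and let $i=\deg(p'-p)$. By Lemma \ref{lem:module}, the leading coefficient of $p'-p$ is a sum $\sum_{r=1}^nk_r\sigma_rc_r$. Using (3) and (2) alternately, we travel from $p$ to a point $p_1\in k_n\xi+V$ such that
\[ p'-p_1=k_n\sigma_nc_ne_i+\eta_1,\qquad\deg\eta_1<i. \]
Choose $l\in D$ with $\deg\eta_1<l<i$. A move (2) leads to $p_2\in k_n\xi+V$ with $p'-p_2=k_nue_l+\eta_1$. By (3), there is a $k_n$-move $\eta$ of degree less than $l$ which leads to the coset $p'+V$. Then $\eta_1-\eta$ lies in $V$ and has degree less than $l$. So a move (1) leads from $p_2$ to $p'-\eta$, and $\eta$ leads from there to $p'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:univ}}

We may assume $H\neq1$. Suppose first that $H$ is generated by $d$ elements. Use the admissible set given as an example in Section \ref{sec:affine}, and take $J=\FF_m\times\Z$ with $m$ even and large enough for $J$ to map onto $Q$. By Lemma \ref{lem:free} and Proposition \ref{prop:affine}, $W$ has a flag of length three. By Proposition \ref{prop:flag}, $X=W\times L_3$ satisfies (i) and (ii). The projections $X\to W\to K\to H$ give a retraction. The number $m$, and the number of orbits of edges in each chain of the flag, are bounded in terms of $d$. Hence so is $r(<_X)$.

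It remains to embed any countable left-ordered group $H=\{h_1,h_2,\dots\}$ into a two-generator one, preserving the ordering. We recall the classical wreath product argument (cf.\ \cite{ne}). For a left-ordered group $G$, let $G^\sharp$ be the group of functions $\Z\to G$ with support bounded below, extended by the shift $t$. Order it first by the exponent of $t$, and then by the first non-trivial value. The functions supported at $0$ form an ordered copy of $G$. If $\hat g$ equals $g$ on $\N$ and $1$ elsewhere, then $g=[\hat g,t]$.

Define $f\colon\Z\to H^\sharp$ by $f(1)=t$, $f(2^n)=\hat h_n$ for $n\geq1$, and $f=1$ elsewhere. Put $f_n(x)=f(x+2^n)$. For $n\geq1$, the supports of $f_n$ and $f_0$ can meet only at $0$, so $[f_n,f_0]=h_n$ in $(H^\sharp)^\sharp$. Thus $H$ lies in the subgroup generated by $f$ and the shift. \qed

\subsection{Computational issues}

We turn to Theorem \ref{thm:bh}, beginning with the easy direction.

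\begin{lemma}\label{lem:decide}
An isolated left ordering of a finitely presented group has solvable order-decision problem.
\end{lemma}
\begin{proof}
Present the group $X$ as a quotient of a free group $E$ of finite rank. Let $S\subset E$ be a finite set whose image lies in the given positive cone $P$ and in no other. Consider functions $\epsilon\colon E\to\{-1,0,1\}$ such that
\begin{itemize}
\item $\epsilon(w^{-1})=-\epsilon(w)$, and $\epsilon(ww')\geq0$ whenever $\epsilon(w),\epsilon(w')\geq0$;
\item $\epsilon=0$ on all conjugates of the relators, and $\epsilon=1$ on $S$.
\end{itemize}
The set $\{\epsilon\geq0\}$ is a monoid whose group of units is $\{\epsilon=0\}$. Hence $\epsilon$ descends to $X$, where it defines an invariant ordering of $X/N$ for the subgroup $N=\{\epsilon=0\}$. Adjoining either $P\cap N$ or $P^{-1}\cap N$ to $\{\epsilon=1\}$ gives a positive cone containing the image of $S$. So $N=1$, and $\epsilon$ is the sign function of $P$.

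The sign function is therefore the only solution of a recursive list of conditions, each involving finitely many values. By compactness, for each $w$ finitely many of these conditions force the value $\epsilon(w)$. An exhaustive search finds them.
\end{proof}

Next we reduce the converse to finitely presented groups. We use the theorem of Birget, Olshanskii, Rips and Sapir \cite{bors} in the following form: every finitely generated group with solvable word problem is an undistorted subgroup of a finitely presented group with a recursive isoperimetric function. In the larger group, both the word problem and membership in the subgroup are then solvable.

\begin{lemma}\label{lem:higman}
If the order-decision problem for $<_H$ is solvable, then $<_H$ extends to a left ordering with solvable order-decision problem of a finitely presented group $H'\supset H$.
\end{lemma}
\begin{proof}
Let $G\supset H$ be given by \cite{bors}. Let $E\subset E'$ be the free groups on nested finite generating sets of $H$ and $G$, and write $a\mapsto\bar a$ for the map $E'\to G$. Mihailova's subgroup $M=\{(a,a')\mid\bar a=\bar a'\}$ of $E'\times E'$ is finitely generated \cite[Chapter IV]{ls}. Thus
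\[ N=\gen{E'\times E',t\mid[t,M]=1}=\Lambda\rtimes(E'\times E') \]
is finitely presented. Here $\Lambda$ is free on elements $t_g$, $g\in G$, with $t=t_1$, and $(a,a')$ sends $t_g$ to $t_{\bar ag\bar a'^{-1}}$.

Identify $E$ with $E\times1$, and put $N_0=\gen{E,tEt^{-1}}$. Since $tet^{-1}=t_1t_{\bar e}^{-1}e$, we have $N_0=\Lambda_0\rtimes E$, where $\Lambda_0$ consists of the reduced words
\[ t_{h_1}t_{h_2}^{-1}\cdots t_{h_{2r-1}}t_{h_{2r}}^{-1},\qquad h_j\in H. \]
So membership in $N_0$ is decidable. The rules $t_ht_{h'}^{-1}\mapsto hh'^{-1}$ and $e\mapsto\bar e$ define a computable homomorphism $\psi\colon N_0\to H$, which kills $tEt^{-1}$.

Now we use Higman's rope trick \cite[Chapter IV]{ls}. Form the HNN extension
\[ H'=\gen{H\times N,\theta\mid\theta n\theta^{-1}=\psi(n)n\ \ (n\in N_0)}. \]
If $r\in E$ is a relator of $H$, then $r=trt^{-1}$ in $N$. Conjugating this equation by $\theta$ shows that the word $r$ in the generators of $H$ is trivial. Hence the relations of $H$ follow from finitely many others: those of $N$, the commutation of generators of $H$ and $N$, and the $\theta$-relations for generators of $N_0$. So $H'$ is finitely presented.

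Killing $H$ and $\theta$ gives a retraction $H'\to N$. Its kernel acts on the Bass--Serre tree with one orbit of vertices, vertex stabilizer $H$, and trivial edge stabilizers. The orbits of edges are indexed by $N/N_0$. So the kernel is $H*\Theta$, where $\Theta$ is free on the elements $\theta_n=n\theta n^{-1}$, with $n$ in a computable transversal of $N/N_0$. Since $n_0\theta n_0^{-1}=\psi(n_0)^{-1}\theta$ for $n_0\in N_0$, any word can be effectively rewritten in the form $(H*\Theta)\rtimes N$. The kernel of $H*\Theta\to H$ is free on the elements $h\theta_nh^{-1}$.

We have obtained a subnormal series of $H'$ whose successive quotients are $E'$, $E'$, $\Lambda$, $H$ and a free group. Given a word, we can find the first quotient in which it is non-trivial, if there is one, and compute its image there. Order $H'$ lexicographically, using $<_H$ on $H$ and the computable Magnus orderings on the free groups.
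\end{proof}

We now encode the set $Y$ by finitely many equations.

\begin{definition}
Let $\mA$ be a finite set of maps of a set $Y$ to itself, and suppose every point of $Y$ has the form $wu$ for a word $w$. We call $(Y,u,\mA)$ {\em finitely presented} if there are finitely many valid equations, of the kinds $w=w'$ and $wu=w'u$, with the following property. Any two words having the same value at $u$ can be transformed into each other by replacing subwords, using equations of the first kind, and rightmost subwords, using equations of the second kind.
\end{definition}

The next lemma is a one-variable form of the equational specifications with hidden functions of Bergstra and Tucker \cite{bt}. Let $S$ denote the successor function on $\N$, and $o$ the zero function.

\begin{lemma}\label{lem:prim}
Every finite set of primitive recursive functions $\N\to\N$ is contained in a finite set $\Phi\ni S$ such that $(\N,0,\Phi)$ is finitely presented.
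\end{lemma}
\begin{proof}
The condition on $\Phi$ says that finitely many valid equations imply $\varphi S^n0=S^{\varphi(n)}0$ for all $\varphi\in\Phi$ and $n\in\N$. It is preserved by finite unions. Call a function {\em specifiable} if it belongs to such a set. The identity is specifiable, and so is a composite of specifiable functions. The functions $o$, $a_0(n)=2n$, $a_1=Sa_0$ and $e(n)=2^n-1$ are specifiable, by their values at $0$ and the equations
\[ oS=o,\qquad a_0S=S^2a_0,\qquad eS=a_1e. \]

The formula $\gen{m,n}=a_1^ma_0(n)=2^m(2n+1)-1$ defines a bijection $\N^2\to\N$. If $f$ and $g$ are specifiable, then so is the function $h=R(g,f)$ given by $h\gen{m,n}=g^mf(n)$: it suffices to add the equations $ha_1=gh$ and $ha_0=f$. In particular, the following are specifiable:
\begin{itemize}
\item the two projections $R(S,o)$ and $R(\mathrm{id},\mathrm{id})$;
\item $f^+=R(a_1,a_0f)$, which sends $\gen{m,n}$ to $\gen{m,f(n)}$;
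\item $R(S^+,e)$, which sends $\gen{m,n}$ to $\gen{n,m}$;
\item $R(a_1S^+,o)\,e$, which sends $n$ to $\gen{n,n}$.
\end{itemize}
Composing these, we see that $n\mapsto\gen{f(n),g(n)}$ is specifiable.

Code tuples by nested pairs. The functions of several variables with specifiable codes include zero, successor and projections, and are closed under substitution. They are also closed under primitive recursion. Indeed, if $h(x,0)=f(x)$ and $h(x,n+1)=g(x,n,h(x,n))$, then $h(x,n)$ is the last coordinate of the $n$-th iterate of $(x,m,y)\mapsto(x,m+1,g(x,m,y))$ at $(x,0,f(x))$, and $R$ performs this iteration.
\end{proof}

\begin{lemma}\label{lem:act}
If $H$ is finitely presented and $<_H$ has solvable order-decision problem, then there is an admissible set $\mA$ such that $(Y,u,\mA)$ is finitely presented.
\end{lemma}
\begin{proof}
Identify $D$ with $\N$ by the enumeration $\frac12,\frac14,\frac34,\frac18,\dots$. Then $u=(1,0)$, and the elements of $F$ become primitive recursive functions. Any function $\N\to\N$ acts $K$-equivariantly on $Y$ through the second factor.

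Let $k_1,\dots,k_m$ be a symmetric generating set of $K$ containing $q$. For $1\leq a\leq m$, put $\rho_a=\rho_{k_a}$ and $p_a(n)=mn+a$. Every positive integer is uniquely of the form $p_a(n)$. So $\kappa(0)=1$ and $\kappa(p_a(n))=\kappa(n)k_a$ define a surjection $\kappa\colon\N\to K$. By Lemma \ref{lem:action} (iv), the non-empty set
\[ \{(n,n')\mid\kappa(n)\omega_+=\kappa(n')\omega_+\} \]
is recursively enumerable. Hence it is the range of a pair $(f,g)$ of primitive recursive functions. Apply Lemma \ref{lem:prim} to obtain a set $\Phi$ containing $o$, $f$, $g$, the $p_a$ and $\Sigma_0\cap F$. Define an equivariant map $\lambda$ by
\[ \lambda(k,n)=(k\kappa(n),0)\quad(k\in K),\qquad\lambda(\omega,n)=(\omega,0)\quad(\omega\in\Omega). \]

Put $\mA=\Phi\cup\{\rho_1,\dots,\rho_m,\pi,\lambda\}$, an admissible set. We take the following valid equations:
\begin{enumerate}
\item those of $(\N,0,\Phi)$;
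\item a finite monoid presentation of the group generated by the $\rho_a$, which is isomorphic to $K$;
\item $\varphi\rho_a=\rho_a\varphi$ and $\varphi\pi=\pi\varphi$ for $\varphi\in\Phi$;
\item $\rho_a\pi=\pi$, $\pi\pi=\pi$ and $\lambda\pi=o\pi$;
\item $\lambda p_a=\rho_a\lambda$ and $\lambda o=o$;
\item $\pi\lambda f=\pi\lambda g$.
\end{enumerate}
By (2), we may write $\rho_k$ for any word in the $\rho_a$ representing this map. By (1), $S^nu$ can be transformed into $p_{a_r}\cdots p_{a_1}ou$, where $\kappa(n)=k_{a_1}\cdots k_{a_r}$. Then (3) and (5) yield
\begin{equation}\label{eqn:lambda}
\lambda\rho_kS^nu=\rho_{k\kappa(n)}u.
\end{equation}
By (1)--(4), \eqref{eqn:lambda} and induction on length, every $wu$ can be transformed into $\rho_kS^nu$ or $\pi\rho_kS^nu$. These have the values $(k,n)$ and $(k\omega_+,n)$.

It remains to connect $\pi\rho_kS^nu$ and $\pi\rho_{k'}S^nu$ when $k\omega_+=k'\omega_+$. Choose $l$ with $\kappa(f(l))=k$ and $\kappa(g(l))=k'$. By (1), \eqref{eqn:lambda} and (6) we derive
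\[ \pi\rho_ku=\pi\lambda fS^lu=\pi\lambda gS^lu=\pi\rho_{k'}u. \]
Now apply $S^n$ and use (3).
\end{proof}

\subsection{A finite presentation of the affine group}

The proof below is modeled on the finite presentations of Steinberg groups by Krsti\'c and McCool \cite{km}, and of permutational wreath products by Cornulier \cite{co}. We have only upper triangular matrices, but the density of $D$ always provides an unused index.

\begin{proposition}\label{prop:fp}
If $\mA$ is admissible and $(Y,u,\mA)$ is finitely presented, then there is a surjection $\widetilde Q\to Q$ such that $\widetilde Q$ and $V\rtimes\widetilde Q$ are finitely presented.
\end{proposition}
\begin{proof}
Choose a positive bound for the lengths of the words in the defining equations. Let $\mW$ be the finite set of all words of at most that length. Let $\widetilde Q$ be generated by $F$ and symbols $d_i(\sigma)$, $t_{ij}(r)$, where $\sigma\in\Sigma_0$, $r\in\mW$ and $i<j$ in $D$, subject to these relations:
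\begin{enumerate}
\item[(Q1)] conjugation by $f\in F$ applies $f$ to the indices;
\item[(Q2)] $[t_{ij}(r),t_{kl}(r')]=1$ if $j\ne k$ and $i\ne l$;
\item[(Q3)] $t_{ij}(r)t_{jk}(r')=t_{ik}(rr')t_{jk}(r')t_{ij}(r)$ if $rr'\in\mW$;
\item[(Q4)] $[d_k(\sigma),t_{ij}(r)]=1$ if $k\ne i,j$, and $d_i(\sigma)t_{ij}(1)d_i(\sigma)^{-1}=t_{ij}(\sigma)$;
\item[(Q5)] $t_{ij}(r)=t_{ij}(r')$ for each defining equation $r=r'$.
\end{enumerate}
Let $\Gamma$ be obtained by adding generators $v_i$, $i\in D$, and these relations:
\begin{enumerate}
\item[(V1)] $fv_if^{-1}=v_{f(i)}$ and $[v_i,v_j]=1$;
\item[(V2)] $v_i$ commutes with $t_{kl}(r)$ and $d_l(\sigma)$ if $l\ne i$;
\item[(V3)] $[t_{ij}(1),v_j]=v_i$;
\item[(V4)] $[t_{ij}(r),v_j]=[t_{ij}(r'),v_j]$ for each defining equation $ru=r'u$.
\end{enumerate}
All the relations hold in $V\rtimes Q$ with $v_i=ue_i$. Killing the $v_i$ retracts $\Gamma$ onto $\widetilde Q$.

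Both groups are finitely presented. Indeed, keep one symbol from each $F$-orbit. Relation (Q1) and the first part of (V1) then say that this symbol commutes with a finitely generated subgroup of $F$. The other relations form finitely many $F$-orbits. We must show that the normal closure of the $v_i$ is $V$.

We will use the following observation. Let $i<j<k$ and $rr'\in\mW$. Suppose that $v\in\Gamma$ commutes with $t_{ij}(r)$, and that $v'=[t_{jk}(r'),v]$ commutes with $v$ and with $t_{ik}(rr')$. Then
\begin{equation}\label{eqn:key}
[t_{ij}(r),v']=[t_{ik}(rr'),v].
\end{equation}
Indeed, conjugating $v$ by the two sides of (Q3) gives $[t_{ij}(r),v']v'v=v'[t_{ik}(rr'),v]v$, and $v'$ commutes with the last commutator.

By induction on $n$, we define elements $v_i(w)$ for all words of length at most $n$, so that:
\begin{enumerate}
\item[(a)] $fv_i(w)f^{-1}=v_{f(i)}(w)$;
\item[(b)] $v_i(w)$ commutes with $t_{kl}(r)$ and $d_l(\sigma)$ if $l\ne i$;
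\item[(c)] all these elements commute with each other;
\item[(d)] $[t_{ij}(1),v_j(w)]=v_i(w)$.
\end{enumerate}
For $n=0$, put $v_i(1)=v_i$. For $w$ of length $n$ and $x\in\mA$, put
\[ v_i(xw)=[t_{ij}(x),v_j(w)],\qquad j>i. \]
This does not depend on $j$, by \eqref{eqn:key} with $(r,r')=(x,1)$ and $v=v_k(w)$. Property (a) follows.

For (b), choose $j\ne k,l$. The given generator then commutes with $t_{ij}(x)$, by (Q2) or (Q4), and with $v_j(w)$.

For (c), consider $v_k(w')$ with $|w'|\leq n+1$, and choose $j\ne k$. By (b), $v_k(w')$ commutes with $t_{ij}(x)$. So it commutes with $v_i(xw)$, provided that it commutes with $v_j(w)$. This holds for $|w'|\leq n$ by induction, and then for $|w'|=n+1$ by the case just proved.

Finally, (d) for $xw$ is \eqref{eqn:key} with $(r,r')=(1,x)$ and $v=v_k(w)$. This completes the induction.

Applying \eqref{eqn:key} to one letter of $r$ at a time, we now obtain
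\begin{equation}\label{eqn:t}
[t_{ij}(r),v_j(w)]=v_i(rw)\qquad(r\in\mW).
\end{equation}
Conjugating (d) by $d_i(\sigma)$ and using (Q4) and (b), we obtain
\begin{equation}\label{eqn:d}
d_i(\sigma)v_i(w)d_i(\sigma)^{-1}=v_i(\sigma w).
\end{equation}
By \eqref{eqn:t}, relation (Q5) gives $v_i(rw)=v_i(r'w)$, and (V4) gives $v_i(r)=v_i(r')$, for the respective defining equations and all $i$. By the definition of $v_i(xw)$, these equalities persist when a common prefix is added. Since $(Y,u,\mA)$ is presented by these equations, $v_i(w)$ depends only on $i$ and $wu$.

Hence $(wu)e_i\mapsto v_i(w)$ defines a surjection from the free abelian group $V$ onto the subgroup $V_0$ generated by all $v_i(w)$. It is an isomorphism, since $\Gamma\to V\rtimes Q$ provides a left inverse. By (a), (b), \eqref{eqn:t} and \eqref{eqn:d}, each generator of $\widetilde Q$ acts on $V_0$ by the corresponding automorphism of $V$. Therefore $V_0$ is normal and $\Gamma=V\rtimes\widetilde Q$.
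\end{proof}

\subsection{Proof of Theorem \ref{thm:bh}}

Clearly (iii) implies (ii), and (ii) implies (i) by Lemma \ref{lem:decide}. Assume (i). By Lemma \ref{lem:higman}, we may suppose that $H$ is finitely presented and non-trivial. Take $\mA$ from Lemma \ref{lem:act} and $\widetilde Q$ from Proposition \ref{prop:fp}. By Lemma \ref{lem:rips}, there is a surjection $J\to\widetilde Q$ with finitely generated kernel $R$, where $J$ is finitely presented and has a flag.

We first check that $V\rtimes J$ is finitely presented. The group $V$ is generated by the $J$-orbit of $v=ue_{1/2}$. The kernel of $\widetilde Q*\gen v\to V\rtimes\widetilde Q$ is normally generated by finitely many elements. They lie in the normal closure of $v$, which is a free group with basis indexed by $\widetilde Q$. In the finitely presented group $\gen{J,v\mid[R,v]=1}$, the normal closure of $v$ is the same free group, with $J$ acting through $\widetilde Q$. Imposing the same finitely many relators gives $V\rtimes J$.

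Now adjoin a finite presentation of $K$, relations saying that $K$ commutes with $J$, and the relations $kvk^{-1}=kue_{1/2}$ for $k$ in a finite symmetric generating set of $K$. Since the $J$-conjugates of $v$ generate $V$, this is a finite presentation of $W=V\rtimes(K\times J)$.

By Proposition \ref{prop:affine}, $W$ has a flag, of length $n$ say, whose ordering extends $<_H$. By Proposition \ref{prop:flag}, the finitely presented group $X=W\times L_n$ has a finitely generated positive cone extending that of $H$. As before, $X$ retracts onto $H$. \qed

\section{Examples}\label{sec:exam}

As far as we know, the groups with finitely generated positive cones in the earlier literature are all finitely presented. The following examples show how special that is.

\subsection{Uncountably many groups with finitely generated positive cones}

The group $\Z^2$ has $2^{\aleph_0}$ orderings. A countable group has only countably many finitely generated positive cones, and admits only countably many embeddings of $\Z^2$. By Theorem \ref{thm:univ}, {\em there are $2^{\aleph_0}$ pairwise non-isomorphic groups having an isolated ordering of uniformly bounded rank}. All but countably many of them have no recursive presentation, and so have unsolvable word problem.

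For a specific example which is not finitely presented, take $H=\Z\wr\Z$: a retract of a finitely presented group is finitely presented. In the same way, Thompson's group $F$ and the finitely generated simple left-orderable groups of Hyde and Lodha \cite{hl} are retracts of groups with finitely generated positive cones.

\subsection{Finitely presented examples with hard word problem}

Ito's amalgamation preserves solvability of the order-decision problem in polynomial time \cite{i2}. For isolated orderings in general there is no such bound.

Let $R$ be a decidable set of positive integers. Following Hall \cite{ha}, let $H_R$ be generated by $a$ and $t$, with relations saying that the elements $c_n=[a,t^nat^{-n}]$, $n\geq1$, are central, and that $c_n=1$ for $n\in R$. This is a central extension of $\Z\wr\Z$ by the free abelian group on the $c_n$ with $n\notin R$. Its lexicographic left ordering is decidable. By Theorem \ref{thm:bh}, $H_R$ lies in a finitely presented group $X_R$ with a finitely generated positive cone. Membership of $n$ in $R$ is equivalent to triviality of a word of length $O(n)$ in $X_R$. Hence {\em no recursive function bounds the time complexity of the word problem for all finitely presented groups with finitely generated positive cones}, although each of these problems is solvable.

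\subsection{Orderings which do not extend}

For an irrational number $\alpha$, order $\Z^2$ by the sign of $m+n\alpha$. This ordering always extends to an isolated ordering of a finitely generated group. By Theorem \ref{thm:bh}, it extends to an isolated ordering of a finitely presented group exactly when $\alpha$ is computable.

The obstruction can also lie in the group. Darbinyan \cite{da} constructed a finitely generated left-orderable group with solvable word problem and no decidable left ordering. It embeds in a finitely presented left-orderable group \cite{bg}. By Theorem \ref{thm:bh}, no finitely presented group containing it has an isolated left ordering.

\begin{thebibliography}{99}

\bibitem{abr} J. Alonso, J. Brum and C. Rivas, {\em Orderings and flexibility of some subgroups of $\mathrm{Homeo}_+(\mathbb R)$}, J. London Math. Soc. 95 (2017).
\bibitem{ars} Y. Antol\'{\i}n, C. Rivas and H. L. Su, {\em Regular left-orders on groups}, arXiv:2104.04475.
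\bibitem{bt} J. A. Bergstra and J. V. Tucker, {\em Algebraic specifications of computable and semicomputable data types}, Theoret. Comput. Sci. 50 (1987).
\bibitem{bors} J.-C. Birget, A. Yu. Olshanskii, E. Rips and M. V. Sapir, {\em Isoperimetric functions of groups and computational complexity of the word problem}, Ann. of Math. 156 (2002).
\bibitem{bg} V. V. Bludov and A. M. W. Glass, {\em Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup}, Proc. London Math. Soc. 99 (2009).
\bibitem{bh} W. W. Boone and G. Higman, {\em An algebraic characterization of groups with soluble word problem}, J. Austral. Math. Soc. 18 (1974).
\bibitem{cfp} J. W. Cannon, W. J. Floyd and W. R. Parry, {\em Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996).
\bibitem{co} Y. Cornulier, {\em Finitely presented wreath products and double coset decompositions}, Geom. Dedicata 122 (2006).
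\bibitem{da} A. Darbinyan, {\em Computability, orders, and solvable groups}, arXiv:1909.05720.
\bibitem{ds} A. Darbinyan and M. Steenbock, {\em Embeddings into left-orderable simple groups}, arXiv:2005.06183.
\bibitem{de} P. Dehornoy, {\em Monoids of $O$-type, subword reversing, and ordered groups}, J. Group Theory 17 (2014).
\bibitem{dd} T. V. Dubrovina and N. I. Dubrovin, {\em On braid groups}, Sb. Math. 192 (2001).
\bibitem{ha} P. Hall, {\em Finiteness conditions for soluble groups}, Proc. London Math. Soc. 4 (1954).
\bibitem{hl} J. Hyde and Y. Lodha, {\em Finitely generated infinite simple groups of homeomorphisms of the real line}, Invent. Math. 218 (2019).
\bibitem{i1} T. Ito, {\em Dehornoy-like left orderings and isolated left orderings}, J. Algebra 374 (2013).
\bibitem{i2} T. Ito, {\em Construction of isolated left orderings via partially central cyclic amalgamation}, arXiv:1107.0545.
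\bibitem{i3} T. Ito, {\em Isolated orderings on amalgamated free products}, arXiv:1405.1163.
\bibitem{km} S. Krsti\'c and J. McCool, {\em Presenting $\mathrm{GL}_n(k\langle T\rangle)$}, J. Pure Appl. Algebra 141 (1999).
\bibitem{ls} R. C. Lyndon and P. E. Schupp, {\em Combinatorial Group Theory}, Springer, 1977.
\bibitem{mmrt} D. Malicet, K. Mann, C. Rivas and M. Triestino, {\em Ping-pong configurations and circular orders on free groups}, Groups Geom. Dyn. 13 (2019).
\bibitem{mr} K. Mann and C. Rivas, {\em Group orderings, dynamics, and rigidity}, Ann. Inst. Fourier 68 (2018).
\bibitem{mc} D. H. McLain, {\em A characteristically-simple group}, Proc. Cambridge Philos. Soc. 50 (1954).
\bibitem{na} A. Navas, {\em A remarkable family of left-ordered groups: central extensions of Hecke groups}, J. Algebra 328 (2011).
\bibitem{ne} B. H. Neumann, {\em Embedding theorems for ordered groups}, J. London Math. Soc. 35 (1960).
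\bibitem{oa} OpenAI, {\em Finite algebraic envelopes and the Boone--Higman conjecture}, preprint, 2026, github.com/openai/math.
\bibitem{rips} E. Rips, {\em Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).
\bibitem{ri} C. Rivas, {\em Left-orderings on free products of groups}, arXiv:1106.2094.
\bibitem{rt} C. Rivas and R. Tessera, {\em On the space of left-orderings of virtually solvable groups}, Groups Geom. Dyn. 10 (2016).
\bibitem{si} A. S. Sikora, {\em Topology on the spaces of orderings of groups}, Bull. London Math. Soc. 36 (2004).
\bibitem{su} H. L. Su, {\em Finitely generated positive cones in $F_n\times\Z$}, arXiv:2608.31103.

\end{thebibliography}

\end{document}
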